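\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{itheorem}{Theorem}
\newtheorem*{iconjecture}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\X{\mathbb{X}}
\def\DD{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fg{\mathfrak{g}}
\def\fp{\mathfrak{p}}
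\def\bn{\mathbf{n}}
\def\sT{\mathsf{T}}
\def\perf{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Chai's invariant ideal problem in the higher dimensional case]{Chai's invariant ideal problem for $p$-divisible groups in the higher dimensional case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed subsets of the characteristic $p$ deformation space of a basic $p$-divisible group with additional structure which are stable under an open subgroup of its automorphism group. They are exactly the closed subsets foliated by central leaves. More precisely, every orbit is analytically Zariski dense in the germ of its central leaf. This extends to arbitrary dimension the statement conjectured by Chai for Lubin--Tate spaces.
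\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X_0$ be a $p$-divisible group over $k=\overline{\F}_p$ with a structure given by a connected reductive group $G$ over $\Q_p$, for instance a polarization. Let $D$ be its deformation space in characteristic $p$, viewed as the spectrum of a complete local ring (cf.\ Definition \ref{def_D}). The compact $p$-adic Lie group $\Aut_G(X_0)$, or an open subgroup of it, acts on $D$. This group is largest when $X_0$ is basic, for example supersingular, and it is then open in the group of $\Q_p$-points of an inner form of $G$. For a Shimura variety, this is the action of the local stabilizer through which prime-to-$p$ Hecke symmetries are seen at a point (\cite{Ch1}).

The problem is to find the closed subsets of $D$ which are stable under an open subgroup of $\Aut_G(X_0)$. The action does not change the geometric isomorphism class of the fibres of the universal $p$-divisible group. So it preserves the loci where this class is constant, which are Oort's central leaves (\cite{Oo}). For a one-dimensional formal group the central leaves are the height strata, and Chai proposed that they explain everything.

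\begin{iconjecture}[Chai, \cite{Ch2}]
Let $X_0$ be a one-dimensional formal group of finite height. The irreducible closed subsets of $D$ which are stable under an open subgroup of $\Aut(X_0)$ are the closures of the height strata.
\end{iconjecture}

Barthel, Heard and Naumann \cite{BHN} related this statement to a conjecture of Hovey and Strickland in chromatic homotopy theory. Beyond dimension one, Chai studied the action at supersingular points of Hilbert modular varieties in \cite{Ch1}. The rigidity theorems of Chai \cite{Ch3} and Chai--Oort \cite{CO} describe invariant formal subschemes inside the central leaf through the closed point, but at a basic point this leaf has dimension zero. The global counterpart of the problem is the Hecke orbit conjecture, which D'Addezio and van Hoften \cite{DvH} proved for Shimura varieties of Hodge type under a condition on $p$. It concerns algebraic subvarieties stable under all prime-to-$p$ Hecke correspondences, and does not apply to arbitrary closed subsets of $D$.

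In this article we solve the problem at every basic point. The proof works for all primes $p$.

\begin{itheorem}[Theorems \ref{theo_main} and \ref{theo_invariant}]
Suppose $X_0$ is basic.
\begin{enumerate}
\item Let $C$ be a complete algebraically closed valued field over $k$, and let $x\in D(\cO_C)$. The germ at $x$ of the analytic Zariski closure of the orbit of $x$ is the germ of the central leaf through $x$.
\item A closed subset of $D$ is stable under an open subgroup of $\Aut_G(X_0)$ if and only if it contains the germ of the central leaf through each of its points.
\end{enumerate}
\end{itheorem}

For example, in the deformation space of a principally polarized supersingular abelian variety, no proper invariant closed subset meets the ordinary locus. The theorem also contains the Lubin--Tate case, for which we claim no priority. In that case every fibre has at most two slopes. The main point here is to allow arbitrary Newton polygons, where a leaf is governed by a non-commutative group.

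That group is the unipotent part $\tilde N$ of the automorphism group of a $G$-bundle on the Fargues--Fontaine curve. Its role for central leaves is due to Caraiani and Scholze \cite{CS}. Each point of the formal leaf through $x$ has a period in $\tilde N$, and the proof rests on two statements. By Proposition \ref{prop_subgroup}, the periods of the points of an orbit closure form a subgroup. By Proposition \ref{prop_big}, they do not lie in a proper algebraic subgroup.

This division into linearity and big monodromy is the one used for Hecke orbits by Chai and Oort and in \cite{DvH}. However, the point $x$ may have only a central stabilizer, so their rigidity theorems do not apply. We use instead that an orbit closure looks the same at $x$ as at its generic point, in the spirit of Gromov's open orbit theorem \cite{Gr}. For the second statement we use de Jong's reverse slope filtration \cite{dJ}, which also underlies D'Addezio's parabolicity theorem \cite{DA}. It is overconvergent, so it can be specialized to an untilt of $C$. There $\Aut_G(X_0)$ acts linearly and moves it through a Zariski dense subset of a flag variety.

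The article is organized as follows. Section \ref{sec_leaves} recalls deformation spaces and central leaves. Section \ref{sec_N} introduces $\tilde N$ and the periods. In section \ref{sec_orbit} we prove Proposition \ref{prop_subgroup} and deduce a criterion for an orbit to be dense in its leaf. In section \ref{sec_density} we prove Proposition \ref{prop_big} and Theorem \ref{theo_main}. Section \ref{sec_invariant} gives the classification of invariant closed subsets.

\section*{Notations}
The following conventions are in force throughout.
\begin{itemize}
\item $k=\overline{\F}_p$ and $\breve\Q_p=W(k)[1/p]$.
\item $\DD$ is the contravariant Dieudonn\'e crystal (\cite{BBM}), with Frobenius $F$. The Frobenius of a coefficient ring or of an abstract isocrystal is written $\varphi$.
\item $C$ is an algebraically closed field over $k$, complete for a non-trivial non-archimedean absolute value. Its valuation ring is $\cO_C$, with maximal ideal $\fm_C$, and $L=W(C)[1/p]$.
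\item A \emph{test ring} is the valuation ring $\cO'$, with maximal ideal $\fm'$, of a second such field which contains $C$ as a \emph{trivially valued} subfield. Every complete noetherian local domain over $C$ admits an injective local $C$-homomorphism to a test ring, since it is a field or is dominated by a discrete valuation ring.
\item For an isocrystal $\fb$ over $L$, we write $\fb^{<\lambda}$, $\fb^{\geq\lambda}$, etc.\ for the sum of the isoclinic parts with slopes in the given range.
\item $\tau=(\tau_1,\dots,\tau_d)$ is a tuple of variables. Exponents $\alpha$ lie in $\Z[1/p]_{\geq0}^d$, and $|\alpha|=\sum\alpha_i$. An exponent is \emph{primitive} if it lies in $\Z^d$ but not in $p\Z^d$.
\end{itemize}

\section{Deformation spaces and central leaves}\label{sec_leaves}

\subsection{Deformation spaces with $G$-structure}
Let $X_0$ be a $p$-divisible group of height $n$ over $k$. Let $R_0=k[[t_1,\dots,t_e]]$ be its universal deformation ring in characteristic $p$, and let $X$ be the universal $p$-divisible group over $D_0=\Spec R_0$. Each $g\in\Aut(X_0)$ induces an automorphism $g$ of $D_0$ and an isomorphism
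\[\tilde g:X\xrightarrow{\sim}g^*X\]
which reduces to $g$ at the closed point. The action on $R_0$ is continuous.

Let $G\subseteq\GL_{n,\Q_p}$ be a connected reductive group, written as the stabilizer of a finite family of tensors $s$. Suppose that the isocrystal of $X_0$ is identified with $(\breve\Q_p^n,b\varphi)$ for some $b\in G(\breve\Q_p)$, and let $J_b$ be the $\varphi$-centralizer of $b$ in $G$. Using $g\mapsto\DD(g)^{-1}$, we set
\[\Aut_G(X_0)=\Aut(X_0)\cap J_b(\Q_p).\]
We call $X_0$ \emph{basic} if $b$ is basic in $G$. Then $J_b\otimes\breve\Q_p=G\otimes\breve\Q_p$, so every open subgroup of $\Aut_G(X_0)$ is Zariski dense in $G\otimes\breve\Q_p$.

\begin{definition}\label{def_D}
A \emph{deformation space with $G$-structure} is a reduced closed subscheme $D=\Spec R$ of $D_0$ such that
\begin{enumerate}
\item $D$ is stable under an open subgroup of $\Aut_G(X_0)$;
\item the tensors $s$ extend to Frobenius invariant tensors, again denoted $s$, of the crystal up to isogeny $\DD(X_{|D})[1/p]$.
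\end{enumerate}
\end{definition}

\begin{example}
For $G=\GL_n$ one may take $D=D_0$, and basic means isoclinic. One may also take the reduced locus over which a polarization of any degree and a given set of endomorphisms extend, provided that the corresponding group of similitudes is connected and reductive. The unramified deformation spaces of Hodge type of \cite{Kis} and \cite{Kim} (for $p>2$) are further examples.
\end{example}

We fix such a space $D$ from now on.

\subsection{Central leaves}
We write $D(\cO_C)$ for the set of local $k$-homomorphisms $R\to\cO_C$. It is a subset of the open polydisc $D_0(\cO_C)=\fm_C^e$. Every prime of $R$ is the kernel of such a point for a suitable $C$. The group $\Aut(X_0)$ acts on $\fm_C^e$ by invertible power series with integral coefficients, hence by isometries.

Fix $x\in D(\cO_C)$ and put
\[\X=X_x\otimes_{\cO_C}C,\qquad Q=C[[t_1-t_1(x),\dots,t_e-t_e(x)]].\]
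Taylor expansion at $x$ gives a homomorphism $R_0\to Q$. The Kodaira--Spencer map of $X$ is an isomorphism over $R_0$, so $X_Q$ is the universal deformation of $\X$. We use its universal property in the following form, which follows from \cite[Theorem 2.16]{RZ} and the rigidity of quasi-isogenies. If $B$ is a $C$-algebra complete for a finitely generated ideal $\mathfrak i$, then the lifts of $\X_{B/\mathfrak i}$ to $B$ are classified by the $C$-homomorphisms $Q\to B$ which send $\fm_Q$ into $\mathfrak i$.

\begin{definition}
The \emph{germ of the central leaf through $x$} is the set $\cC_x$ of points of $\Spec Q$ which lie over $D$ and at which the geometric fibre of $X$ is isomorphic to the base change of $\X$. For a test ring $\cO'$, let $\cC_x(\cO')$ be the set of local $C$-homomorphisms $Q\to\cO'$ with kernel in $\cC_x$.
\end{definition}

Recall from \cite[Lemma 4.3.15]{CS} that, over a perfect strictly henselian local ring, passage to the residue field is an equivalence on isogeny categories of $p$-divisible groups with constant Newton polygon.

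\begin{lemma}\label{lemma_constant}
Let $B$ be a perfect strictly henselian local domain over $C$. Let $y:R\to B$ be a homomorphism congruent to $x:R\to C$ modulo $\fm_B$. Suppose that $X_y$ and $\X$ become isomorphic over an algebraically closed field $\Omega\supseteq B$. Then there is a unique isomorphism $T_y:\X_B\to X_y$ which is the identity modulo $\fm_B$. It respects the tensors $s$.
\end{lemma}

\begin{proof}
The Newton polygons of $X_y$ at the generic point and at the closed point agree, so the Newton polygon is constant. Hence the identity lifts to a quasi-isogeny $T:\X_B\to X_y$.

Self-quasi-isogenies of $\X_\Omega$ are defined over $C$. So there is a self-quasi-isogeny $j$ of $\X$ such that $Tj$ is an isomorphism over $\Omega$. Being an isomorphism is a closed condition (\cite[Proposition 2.9]{RZ}), so $Tj$ is an isomorphism over $B$. Reduction modulo $\fm_B$ shows that $j$ is an automorphism. Thus $T$ is an isomorphism. It is unique because $\Aut(\X_B)\subseteq\Aut(\X_\Omega)=\Aut(\X)$.

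Finally, $\DD(T)(s)$ is a family of Frobenius invariant tensors of the isocrystal of $\X_\Omega$. By the Dieudonn\'e--Manin classification it is defined over $L$. So it equals its reduction modulo $\fm_B$, which is the family of tensors of $\X$.
\end{proof}

\section{The unipotent automorphism group}\label{sec_N}

In this section $\cO'$ is a test ring.

\subsection{Isocrystals and formal groups}\label{subsec_formal}
For $0\neq\varpi\in\fm'$, let $B_\varpi=A_{\mathrm{cris}}(\cO'/\varpi)[1/p]$, which is an $L$-algebra. For an isocrystal $\fb$ over $L$ put
\[\HH(\fb)=(\fb\otimes_LB_\varpi)^{\varphi=1}.\]
This does not depend on $\varpi$. It is the space of global sections of the vector bundle attached to $\fb$ on the Fargues--Fontaine curve of $\mathrm{Frac}(\cO')$, whose slopes are opposite to those of $\fb$ (\cite{FF}). The functor $\HH$ is exact, since the category of isocrystals is semisimple.

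Let $\fa$ be an isocrystal with slopes in $[-1,0)$. Every bounded subset of $\fa$ lies in a $W(C)$-lattice $\cM$ stable under $\varphi^{-1}$ and $p\varphi$. With $\varphi^{-1}$ as Verschiebung, $\cM$ is the module of $p$-typical curves of a $p$-divisible formal group $H$ over $C$. We write $m(u)\in H(C[[u]])$ for the curve attached to $m\in\cM$. We need two standard facts.
\begin{enumerate}
\item[(F1)] Every element of $H(C[[\tau]])$ is uniquely a sum $\sum m_\alpha(\tau^\alpha)$ over the primitive exponents, with $m_\alpha\in\cM$ (Cartier theory, \cite{Zi}).
\item[(F2)] There is an isomorphism of topological groups $\mathcal L:H(\cO')\to\HH(\fa)$ such that
\[\mathcal L(m(u))=\sum_{i\in\Z}\varphi^i(m)\otimes[u^{p^i}]\qquad(m\in\cM,\ u\in\fm')\]
(\cite[Chapitre 4]{FF}, see also \cite{SW}).
\end{enumerate}

\subsection{The group $\tilde N$}
Let $M=\DD(\X)(W(C))[1/p]$, and let $s_x$ be its family of tensors. The Lie algebra $\fg\subseteq\End(M)$ of the stabilizer of $s_x$ is a sub-isocrystal. Put
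\[\fn=\fg^{<0},\qquad\fa=\fn/[\fn,\fn],\qquad N=\exp(\fn).\]
Then $N$ is the stabilizer of $s_x$ in the unipotent $L$-group $N^+=1+\End(M)^{<0}$, and the slopes of $\fa$ lie in $[-1,0)$. We define
\[\tilde N=N(B_\varpi)^{\varphi=1}=\exp\HH(\fn).\]

\begin{lemma}\label{lemma_generation}
A subgroup of $\tilde N$ which maps onto $\HH(\fa)$ is equal to $\tilde N$.
\end{lemma}

\begin{proof}
We first show that if $\cE_1$ and $\cE_2$ are vector bundles with positive slopes on the Fargues--Fontaine curve, then
\begin{equation}\label{eqn_mult}H^0(\cE_1)\otimes H^0(\cE_2)\longrightarrow H^0(\cE_1\otimes\cE_2)
\end{equation}
is surjective. We may assume that $\cE_1$ is semistable. For $m$ large, let $\mathcal K$ be the semistable bundle of rank $m-\operatorname{rk}\cE_1$ and degree $-\deg\cE_1$. By \cite[Theorem 1.1.2]{BFH}, every bundle whose Harder--Narasimhan polygon lies below that of $\mathcal K\oplus\cE_1$, with the same endpoints, is an extension of $\cE_1$ by $\mathcal K$. So there is an exact sequence $0\to\mathcal K\to\cO^m\to\cE_1\to0$. For $m$ large the slopes of $\mathcal K\otimes\cE_2$ are positive, so its $H^1$ vanishes. This proves the surjectivity of \eqref{eqn_mult}.

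Let $\fn=\fn_1\supseteq\fn_2\supseteq\cdots$ be the lower central series, and put $\tilde N_c=\exp\HH(\fn_c)$. Then $\tilde N_c/\tilde N_{c+1}=\HH(\fn_c/\fn_{c+1})$. The commutator map induces the pairing given by the surjection $\fa\otimes\fn_c/\fn_{c+1}\to\fn_{c+1}/\fn_{c+2}$. By \eqref{eqn_mult}, the values of this pairing generate $\tilde N_{c+1}/\tilde N_{c+2}$. By induction on $c$, the intersection of the given subgroup with $\tilde N_c$ maps onto $\tilde N_c/\tilde N_{c+1}$. The lemma follows.
\end{proof}

\subsection{Periods}
Let $y\in\cC_x(\cO')$, and choose $\varpi$ dividing $y(\fm_Q)$. Then $X_y$ and $\X_{\cO'}$ coincide modulo $\varpi$, together with their tensors. So the isomorphism $T_y$ of Lemma \ref{lemma_constant} reduces to an automorphism $n_y$ of $\X_{\cO'/\varpi}$. The \emph{period} of $y$ is
\[\per(y)=\DD(n_y)^{-1}\in\GL(M\otimes_LB_\varpi)^{\varphi=1}.\]

\begin{lemma}\label{lemma_period}
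The map $\per$ is an injection of $\cC_x(\cO')$ into $\tilde N$.
\end{lemma}

\begin{proof}
We have $\HH(\End M)=\End(M)^{\varphi=1}\oplus\HH(\End(M)^{<0})$, and reduction modulo $\fm'$ is the projection to the first summand. Hence $\per(y)\in N^+(B_\varpi)$. It fixes $s_x$, so it lies in $\tilde N$.

Suppose $\per(y)=\per(y')$. The Dieudonn\'e functor over $\cO'/\varpi$ is faithful (\cite[Theorem A]{SW}), so $n_y=n_{y'}$. Then $T_{y'}T_y^{-1}$ is an isomorphism between the lifts $X_y$ and $X_{y'}$ of $\X_{\cO'/\varpi}$. Therefore $y=y'$.
\end{proof}

\section{Orbit closures}\label{sec_orbit}

Let $U\subseteq\Aut(X_0)$ be a closed subgroup preserving $D$. In this section $X_0$ need not be basic.

\subsection{Homogeneity}
Let $\cO$ be the ring of germs at $x$ of analytic functions on $\fm_C^e$, modulo the ideal of germs which vanish at all points of $Ux$ close enough to $x$. Its completion is a quotient $A=Q/I$. The map $R_0\to\cO$ factors through $R$. We call $\Spec A\subseteq\Spec Q$ the \emph{germ of the orbit closure}.

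\begin{lemma}\label{lemma_smooth}
The ring $\cO$ is a ring of convergent power series $C\{\tau_1,\dots,\tau_d\}$.
\end{lemma}

\begin{proof}
The ideal defining $\cO$ is finitely generated. Choose a closed polydisc $\mathbb B$ around $x$ on which its generators are defined, and so small that they vanish on $Ux\cap\mathbb B$. As $U$ acts continuously by isometries, $Ux\cap\mathbb B=U'x$, where $U'$ is the stabilizer of $\mathbb B$, an open subgroup. Let $Y\subseteq\mathbb B$ be the reduced Zariski closure of $U'x$. Then $\cO=\cO_{Y,x}$. The singular locus of $Y$ is a proper closed analytic subset stable under $U'$, so it does not contain $x$.
\end{proof}

We keep the notations $Y$ and $U'$, and use $\tau$ as coordinates on $Y$ near $x$. The points of $Ux$ near $x$ are then certain points $z\in\fm_C^d$, and $x$ is the origin. We write $X_w$ for the pullback of $X$ by a substitution $\tau\mapsto w$.

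\begin{proposition}\label{prop_subgroup}
\begin{enumerate}
\item There is a unique isomorphism $T:\X_{\cO^{\perf}}\to X_{\cO^{\perf}}$ which is the identity at $\tau=0$, and it respects the tensors. In particular $\Spec A\subseteq\cC_x$.
\item For every test ring $\cO'$, the set $\{\per(w)\mid w\in(\fm')^d\}$ of periods of the $\cO'$-points of $\Spf A$ is a subgroup of $\tilde N$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\neq f\in\cO$ and small $\delta>0$, consider the set of points $z$ of the orbit with $|z|<\delta$ and $f(z)\neq0$. These sets are non-empty. Since $\cO$ is a domain, they belong to a common ultrafilter. Let $C^*$ be the corresponding ultrapower of $C$, which is an algebraically closed field. Evaluation at the points $z$ defines an \emph{injective} $C$-homomorphism $\iota:\cO\to C^*$. It extends to an injection of $\cO^{\perf}$.

Let $\epsilon=(\epsilon_1,\dots,\epsilon_d)$ be new variables. If $z=gx$ with $g\in U'$, then $g^{-1}$ maps the completion of $Y$ at $z$ to its completion at $x$. So $\tilde g$ gives an isomorphism $X_{\psi_z(\epsilon)}\simeq X_{z+\epsilon}$ over $C[[\epsilon]]$, where $\psi_z$ is a tuple of power series without constant term. The restriction of this isomorphism to the $p^m$-torsion, modulo $(\epsilon)^m$, is given by a fixed finite number of elements of $C$. We may therefore pass to the ultrapower for each $m$, and then to the limit. We get an isomorphism
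\begin{equation}\label{eqn_ultra}
X_{\psi(\epsilon)}\simeq\iota^*X_{\tau+\epsilon}\qquad\text{over }C^*[[\epsilon]],
\end{equation}
where $\psi$ is a tuple in $C^*[[\epsilon]]$ without constant term.

At $\epsilon=0$, this says that $\X$ and $X_{\cO}$ become isomorphic over $C^*$. So (1) follows from Lemma \ref{lemma_constant}.

By means of $T$, the $p$-divisible group $X_{\tau+\epsilon}$ over $\cO^{\perf}[[\epsilon]]$ is a lift of $\X_{\cO^{\perf}}$. Let $\kappa:Q\to\cO^{\perf}[[\epsilon]]$ be the homomorphism which classifies it.

\noindent{\it Claim: $\kappa(I)=0$.}

The reduction of \eqref{eqn_ultra} at $\epsilon=0$ differs from $\iota^*T$ by an element of $\Aut(\X_{C^*})=\Aut(\X)$. Hence $\iota\circ\kappa$ kills a translate $I'$ of $I$ under the action of $\Aut(\X)$ on $Q$. As $\iota$ is injective, $\kappa(I')=0$. At $\tau=0$ the map $\kappa$ becomes the projection $Q\to A\simeq C[[\epsilon]]$. Thus $I'\subseteq I$. Since $Q$ is noetherian and $I'$ is the image of $I$ under an automorphism, $I'=I$. This proves the Claim.

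So there are a tuple $\kappa(\tau,\epsilon)$ in the ideal $(\epsilon)$ of $\cO^{\perf}[[\epsilon]]$ and an isomorphism $X_{\kappa(\tau,\epsilon)}\to X_{\tau+\epsilon}$ which reduces to $T$ at $\epsilon=0$. Let $w,w'\in(\fm')^d$, and choose $\varpi$ dividing their entries. Substitute $\tau=w$ and $\epsilon=w'-w$, and put $w''=\kappa(w,w'-w)$. We obtain an isomorphism $\beta:X_{w''}\to X_{w'}$ which is congruent to $n_w$ modulo $\varpi$. The uniqueness in Lemma \ref{lemma_constant} gives $\beta T_{w''}=T_{w'}$. Hence $n_wn_{w''}=n_{w'}$, that is,
\[\per(w)^{-1}\per(w')=\per(w'').\qedhere\]
\end{proof}

\subsection{The period series}\label{subsec_series}
After rescaling $\tau$, the map $R\to\cO$ takes values in $\cO_C[[\tau]]$. Let $S=W(\cO_C)[[\tau]]$, with $\varphi(\tau_i)=\tau_i^p$. Choose a basis of $\DD(X)(S)$. It identifies $M$ with $L^n$, and $F=\Phi\varphi$ with $\Phi\in\GL_n(S[1/p])$.

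Let $\Pi$ be the fundamental matrix of horizontal sections for the connection of the crystal relative to $W(\cO_C)$, normalized by $\Pi(0)=1$. The coefficient of $\tau^\alpha$ in $\Pi^{\pm1}$ has entries in $\frac1{\alpha!}W(\cO_C)$. The Frobenius and the tensors are horizontal, so
\[\Phi\,\varphi(\Pi)=\Pi\,\Phi(0),\qquad\Pi(s_x)=s.\]
By the Taylor formula, $\Pi$ also gives the transition isomorphism of the crystal between the origin and any point congruent to it modulo a divided power ideal.

Let $\tilde A$ be the $\tau$-adic completion of $C[\tau^{1/p^\infty}]$. It contains $\cO^{\perf}$. We identify $\tau_i\in S$ with $[\tau_i]\in W(\tilde A)$. Then $W(\tilde A)$ consists of the series $\sum a_\alpha\tau^\alpha$ with $a_\alpha\in W(C)$ such that $a_\alpha\to0$ $p$-adically on each bounded set of exponents. Let $\cP$ be the ring of series with $a_\alpha\in L$ which satisfy the same condition and $|a_\alpha|_p=O(p^{|\alpha|})$. It contains $W(\tilde A)[1/p]$ and the entries of $\Pi^{\pm1}$.

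Let $\sT\in\GL_n(W(\cO^{\perf}))$ be the matrix of $\DD(T)^{-1}$. It satisfies
\[\sT(0)=1,\qquad\Phi\,\varphi(\sT)=\sT\,\Phi(0),\qquad\sT(s_x)=s.\]
The \emph{period series} is
\[\bn=\Pi^{-1}\sT\in\GL(M\otimes_L\cP).\]
Let $w\in(\fm')^d$, and choose $\varpi$ such that $\varpi^{p^2}$ divides $w$. Then the $[w_i]$ are divisible by $p^2$ in $A_{\mathrm{cris}}(\cO'/\varpi)$, so $\tau^\alpha\mapsto[w^\alpha]$ defines a homomorphism $\cP\to B_\varpi$. The description of $\Pi$ as a transition isomorphism gives
\begin{equation}\label{eqn_per}
\per(w)=\bn([w]).
\end{equation}

\begin{lemma}\label{lemma_series}
We have $\bn\in N(\cP)$. Its image $\sum a_\alpha\tau^\alpha$ in $\fa\otimes_L\cP$ satisfies $a_0=0$ and $a_{p\alpha}=\varphi(a_\alpha)$. The $a_\alpha$ with $\alpha$ primitive form a bounded subset of $\fa$.
\end{lemma}

\begin{proof}
The element $\bn=\sum n_\alpha\tau^\alpha$ of $\End(M)\otimes\cP$ is Frobenius invariant, so $n_{p\alpha}=\varphi(n_\alpha)$. Also $n_0=1$. For $\alpha\neq0$, the sequence $\varphi^{-i}(n_\alpha)=n_{\alpha/p^i}$ tends to zero, so $n_\alpha\in\End(M)^{<0}$. As $\bn$ fixes $s_x$, it lies in $N(\cP)$.

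It remains to prove boundedness. Choose a basis of the lattice $\DD(\X)(W(C))$ adapted to the filtration by the $M^{\leq\lambda}$, so that $N^+$ is block upper triangular. Let $\mathcal U\subseteq\GL(M)$ be the open set where the leading principal block minors are invertible. The block Gauss decomposition gives a morphism $\mathcal U\to N^+$ which commutes with right multiplication by $N^+$. The $N$-torsor $N^+\to N^+/N$ is trivial, because $N$ is unipotent and the base is affine. So there is a morphism of $L$-varieties $\pr:\mathcal U\to N$ which commutes with right multiplication by $N$.

The relevant minors of $\sT$ have constant term $1$, so they are units of $W(\tilde A)$. Likewise those of $\Pi$ are units in the ring of divided power series over $W(C)$. From $\sT=\Pi\bn$ we get $\pr(\sT)=\pr(\Pi)\bn$. Thus $\sum a_\alpha\tau^\alpha$ is the difference of a series with bounded coefficients and a series with integral exponents. So the $a_\alpha$ with $\alpha\notin\Z^d$ are bounded. If $\alpha$ is primitive, then $a_\alpha=\varphi(a_{\alpha/p})$ and $\alpha/p\notin\Z^d$.
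\end{proof}

\begin{proposition}\label{prop_criterion}
If the $a_\alpha$ span $\fa$ over $L$, then $\Spec A=\cC_x$.
\end{proposition}

\begin{proof}
Choose $\cM\subseteq\fa$ and $H$ as in section \ref{subsec_formal}, such that $\cM$ contains $a_\alpha$ for all primitive $\alpha$. The sum $\psi=\sum a_\alpha(\tau^\alpha)$ over the primitive exponents is a morphism $\psi:\Spf A\to H$. Let $\cO'$ be a test ring. By (F2) and \eqref{eqn_per}, $\mathcal L(\psi(w))$ is the image of $\per(w)$ in $\HH(\fa)$. So by Proposition \ref{prop_subgroup}, the set $\Sigma=\psi((\fm')^d)$ is a subgroup of $H(\cO')$.

\noindent{\it Claim: $\Sigma=H(\cO')$.}

By an arc we mean the composite of $\psi$ with a morphism $\Spf C[[u]]\to\Spf A$. Choose arcs $\gamma_1,\dots,\gamma_m$, with $m\geq0$ maximal, such that
\[\sigma=\gamma_1(u_1)+\dots+\gamma_m(u_m):\Spf C[[u_1,\dots,u_m]]\longrightarrow H\]
is finite. Let $H_1\subseteq H$ be its image, an integral closed formal subscheme.

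Let $\gamma$ be any arc. Then $\sigma+\gamma(u)$ is not finite, so its fibre over the origin contains a formal curve. The coordinate $u$ is non-zero on this curve, since $\sigma$ is finite. Hence $-\gamma$ factors through $H_1$. A power series which vanishes on all formal curves is zero, so $-\psi$ factors through $H_1$. On the other hand, every point of $H_1(\cO')$ lifts along the finite map $\sigma$. Therefore
\[H_1(\cO')\subseteq\Sigma=-\Sigma\subseteq H_1(\cO').\]
So $H_1(\cO')=\Sigma$ is a group. Since $\cO'$-points are Zariski dense in $H_1\times H_1$, it follows that $H_1$ is a formal subgroup of $H$. Being reduced, it is smooth, hence $p$-divisible. Let $\cM_1\subseteq\cM$ be its module of $p$-typical curves. As $\psi\in H_1(A)$, (F1) shows that $a_\alpha\in\cM_1$ for all primitive $\alpha$. The hypothesis then gives $\cM_1[1/p]=\fa$. So $H_1$ has the same dimension as $H$, and the Claim follows.

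By Lemma \ref{lemma_generation}, every element of $\tilde N$ is now the period of an $\cO'$-point of $\Spf A$. By Lemma \ref{lemma_period}, every $y\in\cC_x(\cO')$ factors through $A$. Each point of $\cC_x$ is the kernel of such a $y$ for some test ring, so $\cC_x\subseteq\Spec A$. The other inclusion is Proposition \ref{prop_subgroup}(1).
\end{proof}

\section{Density of the orbits in central leaves}\label{sec_density}

We can now state the main result.

\begin{theorem}\label{theo_main}
Suppose $X_0$ is basic. Let $D$ be a deformation space with $G$-structure, and let $U\subseteq\Aut_G(X_0)$ be an open subgroup preserving $D$. For every $C$ and every $x\in D(\cO_C)$, the germ at $x$ of the closure of $Ux$ is the germ $\cC_x$ of the central leaf through $x$.
\end{theorem}

The remaining ingredient is the following proposition.

\begin{proposition}\label{prop_big}
Under the hypotheses of Theorem \ref{theo_main}, let $N'\subseteq N$ be an algebraic subgroup over $L$ such that $\bn\in N'(\cP)$. Then $N'=N$.
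\end{proposition}

\begin{proof}[Proof of Theorem \ref{theo_main}]
Let $N'\subseteq N$ be the preimage of the subspace of $\fa$ spanned by the $a_\alpha$. Then $\bn\in N'(\cP)$. By Proposition \ref{prop_big}, the $a_\alpha$ span $\fa$. Now apply Proposition \ref{prop_criterion}.
\end{proof}

In the rest of this section we prove Proposition \ref{prop_big}.

\subsection{The reverse slope filtration}
For $a=\sum[c_j]p^j\in L$ and $r>0$, put
\[|a|_r=\sup_j|c_j|^rp^{-j}\in[0,\infty],\]
and let $|a|_0$ be the $p$-adic absolute value. These are the usual Gauss norms on Witt vectors (\cite[\S5.1]{KL}). For $a=\sum a_\alpha\tau^\alpha\in W(\tilde A)[1/p]$, put $|a|_r=\sup_\alpha|a_\alpha|_r$. These norms are ultrametric and submultiplicative, and their closed balls are $p$-adically closed. Moreover
\begin{equation}\label{eqn_convex}
|\varphi^{-1}(a)|_r=|a|_{r/p},\qquad|a|_{r'}\leq|a|_0^{1-r'/r}\,|a|_r^{r'/r}\quad(0<r'<r).
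\end{equation}

Let $\cR\subseteq W(\tilde A)[1/p]$ be the subring of elements with $|a|_r<\infty$ for some $r>0$, and let $L^\dagger=\cR\cap L$. The ring $\cR$ contains $S[1/p]$ and is stable under $\varphi^{\pm1}$. If a square matrix $E$ over $\cR$ satisfies $|E|_0<1$, then $|E|_r<1$ for small $r$ by \eqref{eqn_convex}, so $1+E$ is invertible over $\cR$. In particular $L^\dagger$ is a field.

Let $z\in\fm_C^d$. If $|a|_r<\infty$, then by \eqref{eqn_convex} the sum $\sum a_\alpha[z^\alpha]$ converges for $|\cdot|_{r'}$ whenever $0<r'<r$. This defines a ring homomorphism
\[\ev_z:\cR\longrightarrow L^\dagger.\]
It commutes with $\varphi$ and does not increase $|\cdot|_0$. The isocrystal of $X_z\otimes C$ is $M_z=(L^n,\ev_z(\Phi)\varphi)$.

The next lemma is a version in families of de Jong's reverse filtration \cite{dJ}.

\begin{lemma}\label{lemma_reverse}
After rescaling $\tau$, there is for each slope $\lambda$ of $M$ a submodule $\Fil^\lambda\subseteq\cR^n$, spanned by part of a basis, with the following properties.
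\begin{enumerate}
\item $\Fil^\lambda$ and $\sT(M^{\geq\lambda})$ span the same module over $W(\tilde A)[1/p]$.
\item For all $z\in\fm_C^d$ we have $\ev_z(\Fil^\lambda)\subseteq M_z^{\geq\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h\geq1$ and a basis of $M$ in which $F^h=\Delta\varphi^h$, where $\Delta$ is diagonal and its entries are powers of $p$ with non-increasing exponents. Applying $\sT$ to this basis gives a matrix $P\in\GL_n(W(\cO^{\perf})[1/p])$. In the basis formed by the columns of $P$ we still have $F^h=\Delta\varphi^h$.

Truncate the Teichm\"uller expansions of the entries of $P$ and $P^{-1}$ at a high power of $p$, and call the results $P'$ and $P''$. They involve only finitely many elements of $\cO^{\perf}$. After rescaling $\tau$, these elements are series with bounded coefficients, so $P'$ and $P''$ have entries in $\cR$. As $|P''P'-1|_0<1$, the matrix $P'$ is invertible over $\cR$. If the truncation is high enough, then in the basis $P'$ we have
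\[F^{-h}=\Delta^{-1}(1+E)\varphi^{-h},\qquad|E|_0<1,\]
where $E$ has entries in $\cR$. Fix $r>0$ with $|E|_r<1$.

Split the basis into a first block, belonging to the slopes $\geq\lambda$, and a second block. For a matrix $Z$ over $W(\tilde A)$, the operator $F^{-h}$ sends the span of the columns of $\binom1Z$ to the span of the columns of $\binom1{\Psi(Z)}$, where
\[\Psi(Z)=\Delta_2^{-1}\bigl(E_{21}+(1+E_{22})Z'\bigr)\bigl(1+E_{11}+E_{12}Z'\bigr)^{-1}\Delta_1,\qquad Z'=\varphi^{-h}(Z).\]
The operation $Y\mapsto\Delta_2^{-1}Y\Delta_1$ multiplies each entry by a positive power of $p$. So $\Psi$ is a $p$-adic contraction, and it has a unique fixed point $Z$. By \eqref{eqn_convex}, $\Psi$ preserves the $p$-adically closed set of matrices with $|Z|_0\leq1$ and $|Z|_r\leq1$. Hence the fixed point has entries in $\cR$. Let $\Fil^\lambda$ be spanned by the columns of $P'\binom1Z$.

Since $P'$ is $p$-adically close to $P$, the span of $\sT(M^{\geq\lambda})$ is also the graph of a matrix over $W(\tilde A)$. It is stable under $F^{-h}$, so (1) follows from the uniqueness of the fixed point.

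On $\Fil^\lambda$, the matrix of $F^{-h}$ is $\Delta_1^{-1}(1+E_{11}+E_{12}Z')$. So the matrix of $F^h$ is divisible by $p^{h\lambda}$. This remains true after applying $\ev_z$, which proves (2).
\end{proof}

\subsection{Specialization to an untilt}

\begin{proof}[Proof of Proposition \ref{prop_big}]
Let $V$ be the representation $\bigotimes_\lambda\bigwedge^{n_\lambda}$ of $\GL_n$, where $\lambda$ runs through the slopes of $M$ and $n_\lambda=\dim M^{\geq\lambda}$. Let $\ell\in V\otimes\cR$ be the tensor product of Pl\"ucker vectors of the $\Fil^\lambda$. Its coordinates generate the unit ideal of $\cR$. Its constant term $\ell_0$ is a Pl\"ucker vector of the flag $(M^{\geq\lambda})_\lambda$. For $m\geq1$ write
\[\Pi^{-1}\ell^{\otimes m}=\sum_\alpha c_{m,\alpha}\tau^\alpha,\qquad c_{m,\alpha}\in V^{\otimes m}\otimes L^\dagger.\]
Each $c_{m,\alpha}$ is a \emph{finite} sum of products of a coefficient of $\Pi^{-1}$ and a coefficient of $\ell^{\otimes m}$, because $\Pi^{-1}$ has integral exponents. Let $h(m)$ be the dimension of the $L$-span of the $c_{m,\alpha}$.

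By Lemma \ref{lemma_reverse}(1), $\Pi^{-1}\ell$ is a multiple of $\bn\ell_0$. So a linear form which vanishes on the $N'$-orbit of $\ell_0^{\otimes m}$ kills every $c_{m,\alpha}$. Thus $h(m)$ is at most the Hilbert function of the closure of $N'\ell_0$ in the projective space of lines of $V$, and
\begin{equation}\label{eqn_upper}
h(m)=O(m^{\dim N'}).
\end{equation}
We will show that $h(m)$ grows at least like $m^{\dim N}$.

\smallskip
\noindent{\it Step 1: choice of the untilt.}
The stabilizer of the line $L\ell_0$ in $\fg$ is $\fg^{\geq0}$. Hence $\dim N$ is the difference of the ranks of the two linear maps
\begin{equation}\label{eqn_ranks}
\xi\longmapsto(\xi s_x,\ \xi\ell_0\wedge\ell_0),\qquad\xi\longmapsto\xi s_x
\end{equation}
on $\mathfrak{gl}_n$. Both are defined over the field $L^\dagger$. For each of them choose a non-zero minor of maximal size. Choose $r>0$ such that $|\cdot|_r$ is finite on these two minors and their inverses, on the coordinates of $\ell$, and on the coefficients of a linear form over $\cR$ which takes the value $1$ at $\ell$.

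Choose $\pi\in\fm_C$ such that $|\pi|^{r'}=1/p$ for some $0<r'<r$. Then $W(\cO_C)/(p-[\pi])$ is the valuation ring $\cO^\sharp$ of a complete algebraically closed field $C^\sharp$ of characteristic zero, and $\cO^\sharp/p=\cO_C/\pi$ (\cite{FF}). The quotient map is bounded by $|\cdot|_{r'}$. By continuity it extends to a homomorphism
\[\theta:\{a\in L\mid|a|_{r''}<\infty\text{ for some }r''>r'\}\longrightarrow C^\sharp.\]
In particular $\theta$ can be applied to all the $c_{m,\alpha}$ and to all the $\ev_z(\ell)$, and $\theta(\ev_z\ell)\neq0$.

Let $G^\sharp\subseteq\GL_{n,C^\sharp}$ be the stabilizer of $\theta(s_x)$. Since $\theta$ preserves the ranks of the maps \eqref{eqn_ranks}, the $G^\sharp$-orbit of the line spanned by $\theta(\ell_0)$ has dimension $\dim N$.

\smallskip
\noindent{\it Step 2: the action of $U$.}
Let $U_1\subseteq U'$ be an open subgroup such that for $g\in U_1$ the coordinates $z$ of $gx$ are divisible by $\pi^2$. Put $z^\sharp=\theta([z])\in(p^2\cO^\sharp)^d$. The isomorphism $\tilde g:X_x\to X_z$ over $\cO_C$ reduces to an automorphism of $X_x\otimes\cO_C/\pi$. Evaluate the Dieudonn\'e crystal on the divided power thickening $\cO^\sharp\to\cO_C/\pi$. By the Taylor formula, the inverse of the induced map is
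\[\rho(g)=\Pi(z^\sharp)^{-1}\cdot\theta\bigl(\DD(\tilde g)^{-1}\bigr)\in\GL_n(C^\sharp).\]
Here $\DD(\tilde g)\in\GL_n(W(\cO_C))$, and $\Pi(z^\sharp)$ is obtained by applying $\theta$ to the coefficients of $\Pi$ and evaluating at $z^\sharp$.

The maximal ideal of $R$ generates a nilpotent ideal of $\cO_C/\pi$. Modulo this ideal $X_x$ is constant and equal to $X_0$, and $\tilde g$ is equal to $g$. By rigidity, this identification lifts to a quasi-isogeny between $X_0$ and $X_x$ over $\cO_C/\pi$ which carries $g$ to $\tilde g$. It also matches the tensors, since they are Frobenius invariant and agree modulo a nilpotent ideal. So it identifies $G^\sharp$ with $G\otimes C^\sharp$, and $\rho$ with the inclusion of $U_1$ in $G(\breve\Q_p)$. As $X_0$ is basic, $\rho(U_1)$ is Zariski dense in $G^\sharp$.

\smallskip
\noindent{\it Step 3: comparison.}
Let $g\in U_1$ and $z=gx$. The matrix $\DD(\tilde g)^{-1}$ is an isomorphism of isocrystals $M\to M_z$. By Lemma \ref{lemma_reverse}(2) and equality of dimensions, $\ev_z(\Fil^\lambda)$ spans $M_z^{\geq\lambda}$. So the vectors $\ev_z(\ell)$ and $\DD(\tilde g)^{-1}\ell_0$ are proportional. Their images under $\theta$ are then proportional, and both are non-zero. It follows that the convergent sum
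\[\sum_\alpha\theta(c_{m,\alpha})\,\theta([z^\alpha])=\Pi(z^\sharp)^{-1}\theta(\ev_z\ell)^{\otimes m}\]
is a non-zero multiple of $(\rho(g)\theta(\ell_0))^{\otimes m}$.

By Step 2, the span of the $\theta(c_{m,\alpha})$ therefore contains the whole $G^\sharp$-orbit of $\theta(\ell_0)^{\otimes m}$. So its dimension is at least the Hilbert function of the closure of the orbit considered in Step 1, which grows like $m^{\dim N}$. A ring homomorphism does not increase the rank of a family of vectors, so this dimension is at most $h(m)$. Together with \eqref{eqn_upper}, this gives $\dim N'\geq\dim N$. Since $N$ is connected, $N'=N$.
\end{proof}

\section{Invariant closed subsets}\label{sec_invariant}

In this section $X_0$ is basic. We call a closed subset of $D$, or a prime of $R$, \emph{invariant} if it is stable under some open subgroup of $\Aut_G(X_0)$.

\begin{theorem}\label{theo_invariant}
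For a closed subset $Z\subseteq D$, the following conditions are equivalent:
\begin{enumerate}
\item $Z$ is invariant;
\item for every $C$ and every $x\in Z(\cO_C)$, the image of $\cC_x$ in $D$ is contained in $Z$;
\item each generic point of $Z$ is the kernel of some $x\in D(\cO_C)$ such that the image of $\cC_x$ is contained in $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose $Z$ is stable under an open subgroup $U$, which we may assume to preserve $D$. For $x\in Z(\cO_C)$, the ideal of $Z$ vanishes on $Ux$, so it maps to zero in $A$. By Theorem \ref{theo_main} we have $\Spec A=\cC_x$, and (2) follows. Clearly (2) implies (3).

Assume (3). Let $\eta$ be a generic point of $Z$, and let $x$ be the given point. By Proposition \ref{prop_subgroup}(1), the ideal of $Z$ maps to zero in the domain $A$, hence in $\cO$. This ideal is finitely generated, so $gx\in Z(\cO_C)$ for all $g$ in some open subgroup. For these $g$ we have $g\eta\in Z$. Intersecting over the finitely many generic points gives an open subgroup which preserves $Z$.
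\end{proof}

For a $p$-divisible group $\mathbb Y$ over $k$, let $\cC(\mathbb Y)\subseteq D$ be the set of points at which the geometric fibre of $X$ is isomorphic to the base change of $\mathbb Y$.

\begin{corollary}\label{coro_leaf}
A prime $\fp\in\cC(\mathbb Y)$ is invariant if and only if it is minimal among the primes in $\cC(\mathbb Y)$.
\end{corollary}

\begin{proof}
Choose $x\in D(\cO_C)$ with kernel $\fp$, and view $\fp$ as a prime of $R_0$. Since $k$ is perfect, a regular system of parameters of $(R_0)_\fp$ has linearly independent differentials at $\fp$. So it maps to part of a regular system of parameters of $Q$, and $(R_0)_\fp\to Q$ is faithfully flat. Hence the image of $\cC_x$ in $D$ consists exactly of the primes in $\cC(\mathbb Y)$ which are contained in $\fp$. Now apply Theorem \ref{theo_invariant} to $Z=V(\fp)$.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item Let $D$ be the full deformation space in characteristic $p$ of an isoclinic $p$-divisible group, or of a principally polarized supersingular $p$-divisible group. Then every invariant closed subset $Z\neq D$ is contained in the non-ordinary locus.
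\item Let $X_0$ be a one-dimensional formal group of height $n$, with Lubin--Tate parameters $u_1,\dots,u_{n-1}$. The invariant primes of $k[[u_1,\dots,u_{n-1}]]$ are the ideals $(u_1,\dots,u_{h-1})$ for $1\leq h\leq n$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the scheme $D$ is integral, and its ordinary locus is an open subset of the form $\cC(\mathbb Y)$. The generic points of $Z$ are invariant, since their stabilizers are closed of finite index in an open subgroup. By Corollary \ref{coro_leaf}, none of them is ordinary.

In (2), a geometric fibre of $X$ is determined up to isomorphism by the height $h$ of its connected part. The corresponding set $\cC(\mathbb Y)$ has the single minimal prime $(u_1,\dots,u_{h-1})$.
\end{proof}

\begin{remark}
The hypothesis that $X_0$ is basic cannot be dropped. If $X_0$ is ordinary and $\dim D_0>0$, the closed point of $D_0$ is invariant, while its central leaf is all of $D_0$. The hypothesis entered the proof only through the Zariski density of $\rho(U_1)$ in $G^\sharp$. In particular, Proposition \ref{prop_subgroup} holds for every $X_0$ and every closed subgroup of $\Aut(X_0)$.
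\end{remark}

\end{document}
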